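\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\swapnumbers

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\M}{{\mathscr M}}
\newcommand{\Gr}{{\mathscr G}}
\newcommand{\Cf}{{\mathscr C}}
\newcommand{\T}{{\mathscr T}}
\newcommand{\fa}{{\mathsf a}}
\newcommand{\fb}{{\mathsf b}}
\newcommand{\fc}{{\mathsf c}}
\newcommand{\fd}{{\mathsf d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title{The Discreteness Problem for $SL_{3}$}
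\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a local field of characteristic zero.  We show that no
algorithm decides whether finitely many given elements of $SL_{3}(\Q)$
generate a discrete subgroup of $SL_{3}(K)$.  The proof encodes a
counter machine in the orbit of a vector under a free group, and then
plays ping-pong between this group and its transpose.
\end{abstract}
\maketitle

\section{Introduction}\label{introduction}

\subsection{}
Let $K$ be a local field of characteristic zero.  The
\emph{discreteness problem} for $SL_{n}(K)$ asks for an algorithm that
takes a finite list of matrices and decides whether they generate a
discrete subgroup.  We take the entries to be rational or algebraic
numbers, so that the input is exact, and by an algorithm we mean a
Turing machine.

For $n=2$ there are many positive results.  Gilman and Maskit
\cite{gilman.maskit} solve the problem for pairs of elements of
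$SL_{2}(\R)$, and it is solvable for all finitely generated
non-elementary subgroups of $SL_{2}(\R)$; see the survey
\cite{kapovich.survey}.  Over a non-archimedean field, Conder
\cite{conder} recognizes the pairs in $SL_{2}$ that generate a discrete
free group.  In higher rank, Kapovich, Leeb, and Porti \cite{klp} give
a procedure that stops exactly on Anosov representations.  It certifies
that some groups are discrete, but gives no answer for the others.

\subsection{}
In the negative direction, Kapovich \cite{kapovich.bss} proves that
discreteness in $PSL_{2}(\C)$ is undecidable in the Blum--Shub--Smale
model, in which the entries are arbitrary complex numbers.  His
argument shows that the discrete locus is not a countable union of
semialgebraic sets.  It therefore gives no information about a
countable set of inputs, such as the rational ones.

The classical source of Turing undecidability for matrix groups is
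Mihailova's construction \cite{mihailova} in a product $F_{2}\times
F_{2}$ of free groups; see \cite{dong.rauzy} for a recent application.
This product does not embed in $SL_{3}(K)$.  The construction also
takes place inside $SL_{4}(\Z)$, all of whose subgroups are discrete in
$SL_{4}(\R)$.

\subsection{}
In this paper we prove that the discreteness problem for $SL_{3}(K)$ is
undecidable, for every $K$ and already for rational matrices.  More
precisely, we construct one finitely generated free group $G\subset
SL_{3}(\Q)$ and a computable sequence $J_{\nu}\in GL_{3}(\Q)$ such that
\[
\Gamma_{\nu}=\langle G,\ J_{\nu}G^{t}J_{\nu}^{-1}\rangle
\]
is discrete if and only if a fixed machine fails to halt on the input
$\nu$ (Theorem \ref{main}).  Here $G^{t}$ is the group of transposes.
By the results quoted above, the size $3$ cannot be lowered for real
non-elementary groups.  The theorem extends to every algebraic group
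that contains $SL_{3}$ up to isogeny (Corollary \ref{groups}).

\subsection{}
We outline the argument.  A pair of counters is stored in a product of
two binary linear forms, that is, in a vector of $K^{3}$.  The group
$G$ is built so that the orbit of one vector $v$ contains the whole run
of the machine.  The matrix $J$ is chosen so that $\xi J\xi^{t}=0$ for
every row vector $\xi$ with $\xi v=0$.  If the machine halts, this
identity puts two elements of $\Gamma$ in special position, and
$\Gamma$ is not discrete.

The work lies in the other case.  The same identity causes unbounded
cancellation in products $gJh^{t}$, so the usual transversality
hypothesis of ping-pong fails.  We show that the relevant matrix
coefficient is, up to a small error, a sum of three terms.  The
logarithms of their sizes stay near three different cosets of a
discrete subgroup of $\R$.  Thus one term always dominates, and there
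is no further cancellation.  To keep these cosets apart along an
infinite computation, we need the expansion factors of $G$ to multiply
to exact powers of one number.  This dictates the constants in
\S\ref{frames}.

\subsection{}
We do not settle the problem for $SL_{2}(\C)$, for $SL_{2}\times
SL_{2}$, or for $Sp_{4}$, none of which contains $SL_{3}$.  The number
of generators of $\Gamma_{\nu}$ is fixed but large, and we prove
nothing about two-generator groups.

\subsection{Related work}
Counter machines and their encoding by prime powers are due to Minsky
\cite{minsky}, and the multiplicative form we use is Conway's
\cite{conway}.  Quartz, Shevchenko, De Sterck, and Liu \cite{qsdl} use
the prime power encoding to prove that mortality is undecidable for
semigroups of $2\times2$ matrices.  Projective ping-pong goes back to
Tits \cite{tits}, and Lemma \ref{product} is a version of the estimates
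for products of proximal maps found in Benoist \cite{benoist}.  We
include its proof.  The only result needed from elsewhere for Theorem
\ref{main} is Minsky's theorem, stated in \S\ref{machine}.

\section{Frames and blocks}\label{frames}
In this section we define the matrices from which $G$ is assembled and
compute their effect on the vectors that store the counters.

\subsection{}\label{conventions}
Since our matrices are rational, we may replace $K$ by the closure of
$\Q$.  So $K=\R$ or $\Q_{p}$.  We give $V=K^{3}$ the maximum norm and
matrices the operator norm.  Covectors are rows, and $p\beta$ is the
rank one matrix made from a vector $p$ and a covector $\beta$.

Let $\lambda\in\Q$ have large absolute value in $K$, and put
\[
\theta=\lambda^{3},\qquad \Lambda=\theta^{2}.
\]
The constants in $O(\ )$, $\ll$, and $\asymp$ depend only on $K$ and on
the machine fixed in \S\ref{machine}.  They do not depend on $\lambda$,
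on the input of the machine, or on any exponents or words.  Constants
that may also depend on $\lambda$ are marked with a subscript.  We
write $y\sim y_{0}$ if $y$ is a nonzero multiple of
$y_{0}+O(|\theta|^{-1})$.  A positive quantity is \emph{lacunary} if it
is $\asymp|\theta|^{j}$ for some $j\in\Z$.

\subsection{}
A \emph{frame} is a system of linear coordinates
$\beta_{1},\beta_{2},\beta_{3}$ on $V$, with dual basis
$p_{1},p_{2},p_{3}$.  We call $\beta_{1}$ and $\beta_{3}$ its
\emph{outer} covectors.  We use four frames $\fa,\fb,\fc,\fd$, in which
$y\in V$ has coordinates $y$, $By$, $Cy$, $CBy$ respectively, where
\[
B=\frac12\begin{pmatrix}1&1&1\\2&0&-2\\1&-1&1\end{pmatrix},\qquad
C=\begin{pmatrix}-1&2&2\\0&1&4\\2&-2&3\end{pmatrix}.
\]
We have $B^{2}=1$, so $B$ exchanges $\fa$ with $\fb$ and $\fc$ with
$\fd$.  The \emph{stray points} of $\fc$ or $\fd$ are the eight vectors
whose coordinates in that frame are
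\begin{equation}\label{stray}
(c,1,0),\quad c\in\{2,-2,-1,3\},\qquad
(0,-3,c),\quad c\in\{8,-8,-13,3\}.
\end{equation}

\begin{lemma}\label{transverse}
Take two different frames, other than the pair $\{\fc,\fd\}$.  The
outer covectors of each are nonzero on all the basis vectors and all
the stray points of the other.
\end{lemma}

\begin{proof}
By symmetry we may omit $\fd$.  We have
\begin{gather*}
C^{-1}=\begin{pmatrix}11&-10&6\\8&-7&4\\-2&2&-1\end{pmatrix},\qquad
CB=\frac12\begin{pmatrix}5&-3&-3\\6&-4&2\\1&-1&9\end{pmatrix},\\
BC^{-1}=\frac12\begin{pmatrix}17&-15&9\\26&-24&14\\1&-1&1\end{pmatrix}.
\end{gather*}
The first and third rows of these matrices, and of $B$ and $C$, have no
zero entry.  The first and third rows of $C^{-1}$ and $BC^{-1}$ vanish
on $(c,1,0)$ only for $c\in\{1,10/11,15/17\}$, and on $(0,-3,c)$ only
for $c\in\{-3,-5,-6\}$.
\end{proof}

\subsection{}\label{crossings}
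The following formulas are to be read in the coordinates of a given
frame.  Put
\[
\alpha(y)=y_{1}-y_{2}+y_{3},\qquad
A^{k}=\operatorname{diag}(\Lambda^{2k},1,\Lambda^{-2k})
\quad(k\in\tfrac12\Z).
\]
For $\fa$ and $\fb$ let $\tau=2$ and $\delta\in\{0,1\}$.  For $\fc$ and
$\fd$ let $\tau=1/2$ and $\delta=0$.  Let $X_{\delta}\in SL_{3}(\Q)$ be
the map that preserves $\alpha$ and acts on the outer coordinates by
\begin{equation}\label{X}
y_{1}\longmapsto\Lambda^{-3\delta}y_{1}+\tau\theta^{-3\delta}\alpha(y),
\qquad
y_{3}\longmapsto\Lambda^{3\delta}y_{3}+2\theta^{3\delta}\alpha(y).
\end{equation}
Its inverse is obtained by changing the signs of $\delta$ and of the
two terms in $\alpha$.  In the frame $\fa$ we also put
\[
p_{*}=(2,3,2)^{t},\qquad
U=\theta^{-1}\bigl(1+(\theta^{3}-1)p_{*}\alpha\bigr).
\]
Since $\alpha(p_{*})=1$, we have $\det U=1$.

A \emph{crossing} is one of the matrices $X_{\delta}^{\pm1}$ or
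$U^{j}$, $j\ne0$.  A \emph{block} is either a matrix $A^{k}$ with $k$ a
nonzero integer, or a product $A^{k'}XA^{k}$ in a single frame.  In the
second case $X$ is a crossing, $|k|\geq1/2$, and either $k'$ is a
nonzero integer or $|k'|\geq5/2$.  A vector is \emph{pure} if two of
its coordinates are $O(|\Lambda|^{-2})$ times the third.

\begin{lemma}\label{blocks}
Let $Y=A^{k'}XA^{k}$ be a block.
\begin{enumerate}
\item We have $Y\sim p_{i}\beta$ for some $i$, where $\beta=\beta_{1}$
if $k>0$ and $\beta=\beta_{3}$ if $k<0$.  Moreover $\|Y\|\gg
|\Lambda|^{2|k|+2|k'|-3/2}$ and
$\|Y\|\gg_{\lambda}\|A^{k'}\|\,\|X\|\,\|A^{k}\|$.
\item If $y$ is pure, then $A^{k'}Xy\sim p_{i}$ for some $i$, and
$\|A^{k'}Xy\|\gg_{\lambda}\|A^{k'}X\|\,\|y\|$.
\item In both statements $i=1$ if $k'\geq5/2$, and $i=3$ if
$k'\leq-5/2$.  The numbers $\|Y\|$ and $\|A^{k'}Xy\|/\|y\|$ are
lacunary.
\end{enumerate}
\end{lemma}

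\begin{proof}
The absolute values of the entries of $X_{1}$ are comparable to the
powers of $|\Lambda|$ with exponents
\begin{equation}\label{table}
\begin{pmatrix}-3/2&-3/2&-3/2\\3/2&3/2&3\\3/2&3/2&3\end{pmatrix}.
\end{equation}
For $X_{1}^{-1}$ the table is rotated by a half turn.  The entries of
$X_{0}^{\pm1}$ are constants, and those in the first and third rows are
nonzero.  All entries of $p_{*}\alpha$ and $1-p_{*}\alpha$ are nonzero,
so all entries of $U^{j}$ are comparable to a single positive power of
$|\theta|$.

Multiplication by $A^{k'}$ adds $2k',0,-2k'$ to the three rows of
exponents.  For the permitted $k'$, each column then has one exponent
that exceeds the others by at least $1/2$, and it lies in the row
claimed in (3) when $|k'|\geq5/2$.  The norms of the three columns
differ by factors $O(|\Lambda|^{3/2})$, which proves (2).
Multiplication by $A^{k}$ adds $2k,0,-2k$ to the columns.  After this
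the first column, if $k\geq1/2$, or the third, if $k\leq-1/2$, exceeds
the others by at least $1/2$.  The remaining claims are read from the
table.
\end{proof}

\begin{lemma}\label{product}
Let $Y_{i}=c_{i}(q_{i}\gamma_{i}+O(\epsilon_{i}))$ for $1\leq i\leq l$,
where the vectors $q_{i}$ and the covectors $\gamma_{i}$ are nonzero and
lie in fixed finite sets, and $\epsilon_{i}\leq|\theta|^{-1}$.  Suppose
that $\gamma_{i+1}(q_{i})\ne0$ for all $i<l$.  Then $Y_{l}\cdots
Y_{1}\sim q_{l}\gamma_{1}$, and
\[
\|Y_{l}\cdots Y_{1}\|\asymp\prod|c_{i}|\prod|\gamma_{i+1}(q_{i})|\cdot
\exp O\Bigl(\sum\epsilon_{i}\Bigr).
\]
\end{lemma}

\begin{proof}
If $y$ lies in a small fixed ball about $q_{i}$, then
\[
Y_{i+1}y=c_{i+1}\gamma_{i+1}(y)\bigl(q_{i+1}+O(\epsilon_{i+1})\bigr).
\]
Put $Z=Y_{l}\cdots Y_{2}$, assuming $l>1$.  By induction $Zy\sim q_{l}$
for all $y$ in the ball about $q_{1}$, and $\|c_{1}Zq_{1}\|$ is given
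by the stated formula.  Choose a coordinate $\beta$ with
$\beta(q_{l})\ne0$.  The linear form $\beta Z$ has no zero on the ball,
so $\|\beta Z\|\ll|\beta Zq_{1}|$.  Also $\|Zy\|\ll|\beta Zy|$ on the
ball, so $\|Z\|\ll\|\beta Z\|$.  Hence $\|Z\|\ll\|Zq_{1}\|$, and the
lemma follows from $ZY_{1}=c_{1}(Zq_{1}\gamma_{1}+O(\epsilon_{1}\|Z\|))$.
\end{proof}

\subsection{}
Identify $y\in V$ with the binary form $y_{1}e^{2}+y_{2}ef+y_{3}f^{2}$.
For integers $n$ and $m$ put $t=\Lambda^{n}$, $s=\Lambda^{m}$, and
\[
x(n,m)=(te+t^{-1}f)\bigl(s(e+f)+s^{-1}(e-f)\bigr).
\]
Then $Bx(n,m)=x(m,n)$.  A \emph{counter vector} is an $x(n,m)$ with
$n\equiv1$ and $m\equiv2\bmod3$.  Its norm is
$\asymp|\Lambda|^{|n|+|m|}$, and so is lacunary.

The first counter \emph{belongs} to the frames $\fa$ and $\fc$, and for
these we put $\omega=1$.  The second belongs to $\fb$ and $\fd$, and
for these we put $\omega=2$.

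\begin{definition}\label{balanced}
A vector is \emph{balanced} in a frame, with integer \emph{ends}
$k_{-}<k_{+}$, if its coordinates are a power of $\theta$ times
\[
(c_{1}\Lambda^{-2k_{+}},\ c_{2},\ c_{3}\Lambda^{2k_{-}}),
\qquad |c_{i}|\asymp1.
\]
\end{definition}

If $y$ is balanced and the integer $k$ is not an end, then $A^{k}y$ is
pure and has lacunary norm.  If $\tilde k$ is the point of
$[k_{-},k_{+}]$ nearest to $k$, then
\begin{equation}\label{overshoot}
\|A^{k}y\|\asymp\|A^{k-\tilde k}\|\,\|A^{\tilde k}y\|.
\end{equation}
The next result says that $\fa$ and $\fb$ increment a counter, while
$\fc$ and $\fd$ test whether one counter is twice the other.

\begin{proposition}\label{step}
Fix a frame and a counter vector $x$.  Let $n$ be the counter that
belongs to the frame and $m$ the other one.  Let $X=X_{\delta}^{\pm1}$.
\begin{enumerate}
\item In $\fa$ or $\fb$, the vector $x$ is balanced with ends $0$ and
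$-n$.  Put $n'=n\pm3\delta$.  Then $A^{n'}XA^{-n}x$ is the counter
vector obtained by replacing $n$ with $n'$.
\item In $\fc$ or $\fd$, if $nm<0$, then $x\sim(4,5,1)$ or
$x\sim(-3,-1,4)$.
\item In $\fc$ or $\fd$, if $nm>0$ and $|m|<|n|$, then $x$ is balanced
with ends $0$ and $-m$.
\item In $\fc$ or $\fd$, if $nm>0$ and $|n|<|m|$, then $x$ is balanced
with ends $0$ and $-n$.  Put $n'=m-n$ if $|m|<2|n|$, and $n'=n$
otherwise.  Then $A^{n'}XA^{-n}x$ equals $x$ if $m=2n$, and is $\sim$ a
stray point if not.
\end{enumerate}
In cases (1) and (4) we have $n'\equiv n\equiv\omega\bmod3$, and
$XA^{-n}x$ is balanced with ends $0$ and $n'$.
\end{proposition}

\begin{proof}
Using $B$, it suffices to compute with $x(n,m)$ in $\fa$ and $\fc$,
assuming only that $3\nmid n$ and $m\equiv2n\bmod3$.

Write the second factor of $x$ as $u_{1}e+u_{2}f$, where
$|u_{1}|\asymp|u_{2}|\asymp|\Lambda|^{|m|}$.  Then
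$x=(tu_{1},\,tu_{2}+t^{-1}u_{1},\,t^{-1}u_{2})$ is balanced as claimed,
and
\[
A^{-n}x=(e+f)(t^{-1}u_{1}e+tu_{2}f).
\]
This vector lies in $\ker\alpha$, so by \eqref{X} the effect of $X$ on
it is to replace $t$ by $\Lambda^{\pm3\delta}t$.  This proves (1).

In the frame $\fc$ the coordinates of $x$ are
\[
ts\,(1,1,0)+\frac st\,(4,5,1)+\frac ts\,(-3,-1,4)+\frac1{ts}\,(0,-3,-5).
\]
This gives (2), (3), and the first claim in (4).  It also gives
\begin{equation}\label{test}
\alpha(A^{-n}x)=4(t-t^{-1})\Bigl(\frac{t^{2}}s-\frac s{t^{2}}\Bigr).
\end{equation}
Thus $X$ fixes $A^{-n}x$ if $m=2n$.  In general, if $0<n<m$, the
leading terms of the coordinates of $(ts)^{-1}XA^{-n}x$ are those of
\[
\bigl(t^{-2}\pm2(t^{2}s^{-2}-t^{-2}),\ 1,\ 1\bigr).
\]
If $m<n<0$, the leading terms for $ts\,XA^{-n}x$ are those of
\[
\bigl(-3,\ -3,\ -5t^{2}\pm8(s^{2}t^{-2}-t^{2})\bigr).
\]
These vectors are balanced with ends $0$ and $n'$.  For $m\ne2n$,
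applying $A^{n'}$ produces the points \eqref{stray}.
\end{proof}

\section{The group of a counter machine}\label{group}
In this section we turn a machine into a finite graph, and represent
the fundamental group of the graph in $SL_{3}(\Q)$.  Proposition
\ref{orbit} describes the orbit of the initial counter vector.

\subsection{}\label{machine}
A counter machine has finitely many states and finitely many registers
$r_{1},\dots,r_{q}$, each holding a nonnegative integer.  In one step it
tests which registers are zero, adds $0$ or $\pm1$ to one register, and
changes state.  It starts with the input $\nu$ in $r_{1}$ and with the
other registers zero.  By Minsky \cite{minsky}, there is a
deterministic counter machine $\M$ for which the set of inputs on which
it halts is not recursive.

We fix such an $\M$.  We may assume that the initial state is never
re-entered.  We may also assume that runs on different inputs never
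reach the same state with the same registers: let $\M$ begin by moving
its input into two registers, one of which is never touched again.

Choose distinct primes $\ell_{0},\dots,\ell_{q}\equiv1\bmod3$ with
$\ell_{0}>10\ell_{i}$ for $i\geq1$, and let $D$ be their product.  After
$r_{0}$ steps we encode the registers by $\kappa=\prod\ell_{i}^{r_{i}}$.
Then $\M$ is described by a list of \emph{instructions}
\[
(\sigma,i)\longmapsto(\sigma',\mu).
\]
Such an instruction says that in state $\sigma$, if $\kappa\equiv
i\bmod D$, we pass to state $\sigma'$ and replace $\kappa$ by
$\mu\kappa$.  Here $\mu>10$, the numerator and denominator of $\mu$ are
$\equiv1\bmod3$, and the denominator $d$ divides $D$ and $i$.  For the
initial state we keep only the instructions with $i$ prime to
$D/\ell_{1}$.

\subsection{}\label{graph}
We build a finite directed graph $\Gr$.  Each edge is labeled by a
frame and a value of $\delta$.  A \emph{pair} is an $\fa$-edge followed
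by a $\fb$-edge.  A \emph{stretch of weight} $(j,j')$ is a nonempty
path of pairs in which the values of $\delta$ add up to $j$ on the
$\fa$-edges and to $j'$ on the $\fb$-edges.

For each non-halting state $\sigma$ take a cycle $Z_{\sigma}$,
consisting of a long stretch of weight $(0,0)$ followed by $D$
stretches of weight $(3,1)$.  Its \emph{entrances} are the vertices
between consecutive pairs of the first stretch.  Its $i$th \emph{exit}
is the end of the $i$th stretch of weight $(3,1)$.

For each instruction take a cycle $Z_{\sigma,i}$, consisting of one
pair of weight $(0,0)$ followed by a stretch of weight $(b,2b+5d)$.
Here $b=(\mu-10)d/3$, a positive integer.  Its entrance is the
beginning of the latter stretch, and its exit is the end.

We join the cycles by edges called \emph{bridges}.  A $\fd$-edge runs
from the $i$th exit of $Z_{\sigma}$ to the entrance of $Z_{\sigma,i}$.
A $\fc$-edge runs from the exit of $Z_{\sigma,i}$ to an entrance of
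$Z_{\sigma'}$, or to a new \emph{terminal} vertex if $\sigma'$ is a
halting state.  A $\fc$-edge runs from a new vertex, the \emph{root},
to an entrance of the cycle of the initial state.  No entrance is used
twice.

A \emph{configuration} is a vertex of $\Gr$ together with a pair
$(n,m)\equiv(1,2)\bmod3$.  Configurations form a graph over $\Gr$, as
follows.  An $\fa$-edge lifts everywhere and adds $3\delta$ to $n$.  A
$\fb$-edge lifts everywhere and adds $3\delta$ to $m$.  A $\fc$-edge
lifts only where $m=2n$, and a $\fd$-edge only where $n=2m$; these
leave the counters unchanged.  The \emph{value} of a lifted bridge is
$\min(|n|,|m|)$.  The cycles lift to doubly infinite paths, which we
call \emph{lines}.

Let $\Cf=\Cf_{\nu}$ be the connected component containing the
\emph{initial} configuration, which lies over the root and has counters
$(\ell_{1}^{\nu},2\ell_{1}^{\nu})$.

\begin{lemma}\label{tree}
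\begin{enumerate}
\item A line has at most one outgoing bridge, and all its incoming
bridges have the same counters.
\item All bridges in $\Cf$ have positive counters.  If a line of $\Cf$
has an incoming and an outgoing bridge, the outgoing one comes later
along the line and has more than twice the value.
\item The graph $\Cf$ is a tree, and it has only one configuration over
the root.
\item It has a configuration over a terminal vertex if and only if $\M$
halts on $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a given cycle, each stretch of nonzero weight changes both $m-2n$
and $n-2m$ by fixed nonzero amounts.  This proves (1).

On a line over $Z_{\sigma}$, the pair $(\kappa,2\kappa)+j(9,3)$
satisfies $n=2m$ exactly when $j=\kappa$.  It then equals
$(10\kappa,5\kappa)$ and lies over the exit numbered $\kappa\bmod D$.
On a line over $Z_{\sigma,i}$, the pair
$(10\kappa,5\kappa)+j(3b,6b+15d)$ satisfies $m=2n$ exactly when
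$j=\kappa/d$.  It then equals $(\mu\kappa,2\mu\kappa)$.  So the two
bridges have counters of the same sign, and (2) follows.  We also see
that following outgoing bridges carries out the instructions of $\M$.

Collapse each line to a point.  In the resulting graph every vertex has
at most one outgoing edge, and by (2) there are no directed cycles.
Hence $\Cf$ is a tree, and the forward paths from any two of its lines
meet.  This proves (4).  Suppose $(\kappa,2\kappa)$ is a second
configuration of $\Cf$ over the root.  Its line has an outgoing bridge,
so $\kappa$ is prime to $D/\ell_{1}$.  Its forward path meets that of
the initial configuration, so $\kappa$ has no prime factor outside $D$.
Thus $\kappa$ encodes an input, and this input is $\nu$ by our
assumption on $\M$.
\end{proof}

\subsection{}\label{words}
Call each end of an edge of $\Gr$ a \emph{port}, and give each terminal
vertex one extra port with frame $\fa$.  Any two ports at the same
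vertex have frames to which Lemma \ref{transverse} applies.  We enlarge
$\Gr$ and assign matrices, each written in the relevant frame:
\begin{itemize}
\item each edge of $\Gr$ receives $A^{\omega}X_{\delta}A^{-\omega}$;
\item at each port we attach a loop with matrix $A^{3}$;
\item at each extra port we attach a second loop with matrix $AUA^{-1}$.
\end{itemize}
A reversed edge receives the inverse matrix.  We multiply along paths
from right to left, and use the same letter for a reduced path and its
matrix.  Let $G$ be the fundamental group of the enlarged graph, based
at the root.  It does not depend on $\nu$.

Cut a reduced path wherever it arrives at a vertex by one port and
leaves by another.  Each resulting \emph{piece} has the form $A^{k}$
with $0\ne k\in3\Z$, or the form
\begin{equation}\label{piece}
A^{k_{l}}X^{(l)}A^{k_{l-1}}\cdots A^{k_{1}}X^{(1)}A^{k_{0}}.
\end{equation}
Here the $X^{(i)}$ are crossings, $k_{0}\equiv-\omega$ and
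$k_{l}\equiv\omega\bmod3$, and the inner exponents are nonzero
multiples of $3$.  We call the displayed factors, labeled by their
ports or edges, the \emph{syllables} of the path.  An \emph{initial
segment} consists of the first few syllables, where a final syllable
$A^{k}$ may be shortened to $A^{k'}$ for an integer $k'$ between $0$
and $k$.

Split each inner syllable of \eqref{piece} as
$A^{k}=A^{\pm1/2}A^{k\mp1/2}$, where $\pm$ is the sign of $k$.  This
writes the path as a product of blocks.  Consecutive blocks satisfy the
hypothesis of Lemma \ref{product}.  Inside a piece this follows from
Lemma \ref{blocks} (3), and between pieces from Lemma \ref{transverse}.
We draw three conclusions for a nonempty reduced path $g$.
\begin{itemize}
\item[(P1)] We have $g\sim p\beta$, where $\beta$ is an outer covector
of the first port and $p$ is a basis vector of the last.
\item[(P2)] If $g=g'w$ is a cut between blocks, then
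$\|g\|\asymp\|g'\|\,\|w\|$.  If $w$ is any initial segment, then
$\|g\|\gg_{\lambda}\|gw^{-1}\|\,\|w\|$.
\item[(P3)] Only finitely many reduced paths have norm below a given
bound.
\end{itemize}
Indeed, Lemma \ref{product} applies to $g$, $g'$, and $w$ separately,
which gives (P1) and the first part of (P2).  The lower bounds in Lemma
\ref{blocks} (1) give the rest.  In particular, $G$ embeds in
$SL_{3}(\Q)$.

\subsection{}\label{basis}
Put $n_{0}=\ell_{1}^{\nu}$.  In the frame $\fc$, which is the frame of
the only port at the root, let
\[
v=\Lambda^{-3n_{0}}x(n_{0},2n_{0}),\qquad z'=(1,0,0),\qquad z=(1,0,-1).
\]
Since $v=(1,1,0)+O(|\theta|^{-1})$, these vectors form a basis whose
determinant has absolute value $\asymp1$.  Let $\eps$ be the covector
with $\eps(v)=\eps(z)=0$ and $\eps(z')=1$.  Then
$\eps=(1,-1,1)+O(|\theta|^{-1})$, and $(1,-1,1)$ is nonzero on all
basis vectors and stray points of $\fc$.

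If $w$ is an initial segment of a reduced path from the root, then
\begin{equation}\label{inverse}
\|w^{-1}\|\ll_{\lambda}\|w\|\,\|wv\|.
\end{equation}
To see this, we change the last exponent of $w$ by a bounded amount and
assume that $w$ is itself a reduced path.  By (P1) applied to $w^{-1}$,
we have $\|w^{-1}\|\ll\|\eps w^{-1}\|$.  But $\eps w^{-1}$ is a bounded
multiple of the cross product $wv\times wz$.

By Proposition \ref{step}, each edge of $\Cf$, in either direction,
determines a block $A^{n'}XA^{-n}$ that carries one counter vector to
the other.  So each path in the tree $\Cf$ that starts at the initial
configuration and does not backtrack determines a reduced path $w$ from
the root.  We call such a $w$ \emph{exact}.

\begin{lemma}\label{exact}
If $w$ is exact, then $\|w\|$ and $\|wv\|$ are lacunary.
\end{lemma}

\begin{proof}
The vector $wv$ is a counter vector times a power of $\theta$.  For
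$\|w\|$ the point is that the constants must not grow with the length
of $w$.

By Lemma \ref{tree}, the path first crosses some bridges forward, with
increasing values, and then crosses some bridges backward, with
decreasing values.  Between two consecutive bridges both counters are
at least the smaller of the two values.  On a single line, each counter
takes a given value only $O(1)$ times, since both counters increase
around every cycle.  Thus for each $i\geq1$, only $O(i)$ of the blocks
$A^{n'}XA^{-n}$ of $w$ have $|n|=i$.

We apply Lemma \ref{product}.  We may ignore $O(1)$ blocks and
junctions, since each contributes a lacunary factor.  If $|n|>10$, then
\eqref{table} shows that we can take $\epsilon=|\Lambda|^{-|n|}$ for the
block.  So the sum of the errors is bounded.  The dominant entry of
such a block is in position $(1,3)$ if $n>0$, and $(3,1)$ if $n<0$.  Up
to sign and a power of $\theta$, it equals $2$ for the frames $\fa$ and
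$\fb$, and $1/2$ for a bridge.

A junction between an $\fa$-block and a $\fb$-block contributes a
corner entry of $B$, namely $1/2$.  Now consider a bridge.  With $O(1)$
exceptions the path runs along the two adjoining lines in the same
direction, both forward or both backward.  Then one neighboring block
has frame $\fa$ and the other has frame $\fb$.  The two junctions
together contribute
\[
(CB)_{31}(C^{-1})_{31}=-1\qquad\text{or}\qquad C_{31}(BC^{-1})_{31}=1.
\]
So a bridge with its two junctions also contributes $\pm1/2$.  The
factors $2$ and $\pm1/2$ alternate along the path and cancel.
\end{proof}

\subsection{}\label{tracks}
For the rest of this section assume that $\M$ does not halt on $\nu$.
Then $\Cf$ contains no terminal configuration.

Let $x$ be the counter vector of a configuration in $\Cf$, and choose a
port at its vertex.  We define the \emph{track} of $x$ through this
port according to the cases of Proposition \ref{step}.  It is
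$A^{n'}XA^{-n}$ in cases (1) and (4), it is empty in case (2), and it
is $A^{-m}$ in case (3).  Let $\T$ be the set of initial segments of
sequences formed by an exact path followed by a track, where the track
does not use the port by which the path arrived.

There is only one track through each port.  Hence, given two elements
of $\T$, either one is an initial segment of the other, or both begin
with the same exact path and then leave by different ports.  For $g\in
G\setminus\{1\}$, let $w_{g}$ be the longest initial segment of $g$
that lies in $\T$, and put
\[
\phi(g)=\|gv\|/\|g\|.
\]

\begin{proposition}\label{orbit}
For every $g\in G\setminus\{1\}$ the following hold.
\begin{enumerate}
\item $|\eps(gz)|\asymp\|g\|$ and $|\eps(gv)|\asymp\|gv\|$.
\item $\phi(g)$ is lacunary.
\item $\|gv\|\gg_{\lambda}\|gw_{g}^{-1}\|\,\|w_{g}v\|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both outer coordinates of $z$ are nonzero, so the first estimate in (1)
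follows from (P1).

Write $g=g'w$, where $w$ is the longest initial product of pieces that
is exact.  By Lemma \ref{tree} (3), the path $g'$ is nonempty.  Let $x$
be the counter vector proportional to $wv$.  We will write
$g'=g_{2}g_{1}$, where $g_{1}$ consists of at most two blocks, so that
$\|g_{1}x\|$ is lacunary and $g_{1}x\sim y_{0}$ for some $y_{0}$ in a
fixed finite set.  If $g_{2}$ is nonempty, the covector of its first
block will be nonzero on $y_{0}$.  If $g_{2}$ is empty, $y_{0}$ will be
a basis vector or stray point of the last port.

Apply Proposition \ref{step} at the first port of $g'$.  In case (2) we
take $g_{1}=1$.  Suppose next that $g'$ begins with the whole track
$A^{n'}XA^{-n}$.  Since $3\nmid n'$, the piece ends there.  Since $w$ is
maximal, we are in case (4) with $m\ne2n$.  We take $g_{1}$ to be the
track.  Then $y_{0}$ is a stray point, and Lemma \ref{transverse} gives
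what we need.

In all remaining cases, $g'$ follows the track until it applies a
syllable $A^{k}$ to a balanced vector $y$, with $k$ not an end of $y$.
This happens at its first or third syllable.  (In case (3) it happens
at the first, because $-m$ is congruent to neither $0$ nor $-\omega$.)
The vector $A^{k}y$ is pure.  If the piece ends with $A^{k}$, we end
$g_{1}$ there.  If not, then $A^{k}$ is followed by a factor $A^{k'}X$
that completes a block, and we end $g_{1}$ after this factor.  By Lemma
\ref{blocks} (2), in both cases $y_{0}$ is a basis vector.  The next
covector is nonzero on it by Lemma \ref{blocks} (3) or Lemma
\ref{transverse}.

It follows from Lemma \ref{product} that
$\|g'x\|\asymp\|g_{2}\|\,\|g_{1}x\|$, and that $gv\sim$ a basis vector
or stray point of $\fc$.  This proves (1).  By (P2),
\[
\phi(g)\asymp\frac{\|g_{1}x\|}{\|g_{1}\|\,\|x\|}\cdot\frac{\|wv\|}{\|w\|},
\]
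so (2) follows from Lemmas \ref{blocks} and \ref{exact}.

For (3) it is enough to show that the part of $g_{1}w$ after $w_{g}$
multiplies the norm of $w_{g}v$ by $\gg_{\lambda}$ its own norm.  In
the first two cases this part is empty.  In the remaining cases $w_{g}$
ends with $A^{\tilde k}$, in the notation of \eqref{overshoot}.  The
claim then follows from \eqref{overshoot} and Lemma \ref{blocks} (2).
\end{proof}

\section{Undecidability}\label{undecidability}
We keep the notation of \S\ref{group}, and now join $G$ to its
transpose.

\subsection{}\label{defJ}
Let $j$ be a large positive integer, and put $N=\lambda\theta^{j}$ and
$R=\lambda^{2}\theta^{j}$.  Define
\[
\Omega=z'z^{t}-zz'^{\,t},\qquad
J=J_{\nu}=vv^{t}+Nvz^{t}+Rzv^{t}+\Omega.
\]
With respect to the basis $v,z',z$ and its dual,
\[
J=\begin{pmatrix}1&0&N\\0&0&1\\R&-1&0\end{pmatrix},\qquad
J^{-1}=\begin{pmatrix}1&-N&0\\R&-NR&-1\\0&1&0\end{pmatrix}.
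\]
Thus $J$ has two properties:
\begin{gather}
\xi J\xi^{t}=0\quad\text{whenever $\xi(v)=0$},\label{isotropic}\\
J^{-1}=-NR\,\bigl(\eps^{t}\eps+O(|N|^{-1})\bigr).\label{gate}
\end{gather}
By \eqref{gate}, to control an alternating word it suffices to compare
the scalar $\eps gJh^{t}\eps^{t}$ with the norm of $gJh^{t}$.
Proposition \ref{orbit} handles the first three terms of $J$.  The next
lemma handles $\Omega$.

\begin{lemma}\label{skew}
Suppose that $\M$ does not halt on $\nu$.  Let $g,h\in
G\setminus\{1\}$, and put $\phi=\phi(g)+\phi(h)$.  There is a number
$\psi$, either zero or lacunary, such that
\[
\frac{|\eps g\Omega h^{t}\eps^{t}|}{\|g\|\,\|h\|}=\psi+O_{\lambda}(\phi),
\qquad
\frac{\|g\Omega h^{t}\|}{\|g\|\,\|h\|}\ll_{\lambda}\psi+\phi.
\]
\end{lemma}

\begin{proof}
Let $w$ be a common initial segment, and write $g=g'w$ and $h=h'w$.
Put $\zeta=wz'\times wz$, a covector.  For any covectors $\xi$ and
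$\eta$ we have
\[
\xi\,w\Omega w^{t}\eta^{t}=\det(\zeta,\xi,\eta).
\]
By \eqref{inverse}, $\|\zeta\|\ll\|w^{-1}\|\ll_{\lambda}\|w\|\,\|wv\|$.
We use the two alternatives of \S\ref{tracks}.

Suppose first that one of $w_{g},w_{h}$ is an initial segment of the
other.  Say the shorter one is $w_{h}$, and take $w=w_{h}$.  By (P2)
and Proposition \ref{orbit} (3),
\[
\|g\Omega h^{t}\|\ll_{\lambda}\|g'\|\,\|w\|\cdot\|h'\|\,\|wv\|
\ll_{\lambda}\|g\|\,\|hv\|.
\]
So we may take $\psi=0$.

Otherwise we take $w$ exact, with $g'$ and $h'$ beginning at different
ports.  Put $x=wv$.  We use the identity
\[
\det(\zeta,\xi,\eta)\,x=\zeta(x)\,\xi\times\eta
+\xi(x)\,\eta\times\zeta+\eta(x)\,\zeta\times\xi,
\]
in which $\zeta(x)=\det(z',z,v)$ has absolute value $\asymp1$.  Let
$\xi=\xi_{0}g'$ and $\eta=\eta_{0}h'$, where $\xi_{0}$ and $\eta_{0}$
are bounded.  By the bound on $\zeta$ and by (P2), the last two terms
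have norm $\ll_{\lambda}\|x\|\,\|g\|\,\|h\|\,\phi$.  Hence
\begin{equation}\label{cross}
\frac{|\xi_{0}g\Omega h^{t}\eta_{0}^{t}|}{\|g\|\,\|h\|}
=\frac{|\zeta(x)|\,\|\xi\times\eta\|}{\|x\|\,\|g\|\,\|h\|}
+O_{\lambda}(\phi).
\end{equation}
We always have $\|\xi\times\eta\|\ll\|g'\|\,\|h'\|$.  If
$\xi_{0}=\eta_{0}=\eps$, then by (P1) the covectors $\xi$ and $\eta$
have norms comparable to $\|g'\|$ and $\|h'\|$, and are $\sim$ outer
covectors of two different ports at one vertex.  These are not
proportional, by Lemma \ref{transverse}.  So in this case
$\|\xi\times\eta\|\asymp\|g'\|\,\|h'\|$.  Let $\psi$ be the
corresponding main term of \eqref{cross}.  Both estimates follow, and
$\psi\asymp\|w\|^{-2}\|wv\|^{-1}$ is lacunary by Lemma \ref{exact}.
\end{proof}

\begin{proposition}\label{nocancel}
Fix $\lambda$ with $|\lambda|$ sufficiently large.  There is a constant
$c>0$ with the following property for all sufficiently large $j$.  If
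$\M$ does not halt on $\nu$, and $g,h\in G\setminus\{1\}$, then
$M=gJh^{t}$ satisfies
\[
|\eps M\eps^{t}|\geq c\,\|M\|,\qquad
\|M\|^{2}\geq c\,\|g^{-1}\|\,\|h^{-1}\|.
\]
Neither $c$ nor the lower bounds on $|\lambda|$ and $j$ depend on $\nu$.
\end{proposition}

\begin{proof}
We have
\[
\eps M\eps^{t}=\eps(gv)\eps(hv)+N\eps(gv)\eps(hz)+R\eps(gz)\eps(hv)
+\eps g\Omega h^{t}\eps^{t}.
\]
Divide the absolute values of the four terms by $\|g\|\,\|h\|$.  The
first becomes $O(\phi)$, and the last becomes $\psi+O_{\lambda}(\phi)$.
By Proposition \ref{orbit}, the middle two become numbers
\[
T_{1}\asymp|N|\phi(g)\asymp|\lambda|^{3i+1},\qquad
T_{2}\asymp|R|\phi(h)\asymp|\lambda|^{3i'+2},
\]
for some integers $i$ and $i'$.  On the other hand, $\psi=0$ or
$\psi\asymp|\lambda|^{3i''}$.  The constants in these comparisons do
not depend on $\lambda$ or $j$.  So we may fix $\lambda$ such that the
largest of $T_{1},T_{2},\psi$ is always at least $8$ times each of the
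others.  Call the largest one $T$.

Since $T\gg|N|\phi$, the errors $O_{\lambda}(\phi)$ add up to less than
$T/4$ when $j$ is large.  Then
\[
|\eps M\eps^{t}|\geq\tfrac12\,T\,\|g\|\,\|h\|.
\]
By Lemma \ref{skew}, $\|M\|\ll_{\lambda}T\|g\|\,\|h\|$.  This gives the
first inequality.  We also obtain
\[
\|M\|^{2}\gg T_{1}T_{2}\|g\|^{2}\|h\|^{2}\gg\|g\|\,\|gv\|\,\|h\|\,\|hv\|,
\]
and the second inequality follows from \eqref{inverse}.
\end{proof}

\subsection{}
We can now prove the main result.

\begin{theorem}\label{main}
Let $K$ be a local field of characteristic zero.  There are a finitely
generated free group $G\subset SL_{3}(\Q)$ and a computable sequence
$J_{\nu}\in GL_{3}(\Q)$ such that the groups $\Gamma_{\nu}=\langle
G,J_{\nu}G^{t}J_{\nu}^{-1}\rangle$ satisfy the following.
\begin{enumerate}
\item If $\M$ does not halt on $\nu$, then $\Gamma_{\nu}$ is the free
product of its two factors and is discrete in $SL_{3}(K)$.
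\item If $\M$ halts on $\nu$, then $\Gamma_{\nu}$ is not discrete.
\end{enumerate}
Consequently no algorithm decides whether a finite subset of
$SL_{3}(\Q)$ generates a discrete subgroup of $SL_{3}(K)$.
\end{theorem}

\begin{proof}
We fix $\lambda$ as in Proposition \ref{nocancel}, and then fix $j$
large.  Neither depends on $\nu$.  Thus $G$ is a fixed group and
$J_{\nu}$ is computable from $\nu$.

Suppose that $\M$ does not halt on $\nu$.  Let $M=gJh^{t}$ with
$g,h\ne1$, and let $y$ lie in a small ball about $\eps^{t}$, whose
radius depends only on $c$.  Then $|\eps My|\geq c\|M\|/2$.  By
\eqref{gate},
\[
J^{-1}My=-NR\,(\eps My)\,\bigl(\eps^{t}+O_{\lambda}(|N|^{-1})\bigr).
\]
For large $j$ the last factor lies in the same ball, and the scalar in
front of it has absolute value at least
$2(\|g^{-1}\|\,\|h^{-1}\|)^{1/2}$.  Now let
\begin{equation}\label{alternating}
\gamma=g_{1}\,(Jh_{1}^{t}J^{-1})\cdots g_{l}\,(Jh_{l}^{t}J^{-1}),
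\qquad g_{i},h_{i}\in G\setminus\{1\}.
\end{equation}
Iterating the estimate, we find
\[
\|J^{-1}\gamma J\|\gg
2^{l}\prod_{i}\bigl(\|g_{i}^{-1}\|\,\|h_{i}^{-1}\|\bigr)^{1/2}.
\]
By (P3), only finitely many words \eqref{alternating} have norm below a
given bound.  Any element of the abstract free product can be put in
the form \eqref{alternating} by multiplying it, if necessary, on the
left by a fixed element of the first factor and on the right by a fixed
element of the second.  Hence the map from the free product to
$SL_{3}(K)$ is proper.  Its image is therefore discrete, and its kernel
is finite.  The kernel is trivial because the free product is
torsion-free.  This proves (1).

Now suppose that $\M$ halts on $\nu$.  By Lemma \ref{tree} there is an
exact path $w_{0}$ to a terminal configuration, with counters $(n,2n)$
and $n>0$.  Working in the frame $\fa$, put
\[
w=A^{-n}w_{0},\qquad \xi=\alpha w,\qquad p=w^{-1}p_{*}.
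\]
Then $\xi(p)=1$, and $\xi(v)=0$ by the proof of Proposition \ref{step}
(1).  Since $n\equiv1\bmod3$, the group $G$ contains
\[
U_{1}=w^{-1}Uw=\theta^{-1}\bigl(1+(\theta^{3}-1)p\xi\bigr).
\]
So $\Gamma_{\nu}$ contains
\[
U_{2}=JU_{1}^{t}J^{-1}=\theta^{-1}\bigl(1+(\theta^{3}-1)p'\xi'\bigr),
\qquad p'=J\xi^{t},\quad\xi'=p^{t}J^{-1}.
\]
By \eqref{isotropic} we have $\xi(p')=0$.

We claim that $\xi'(p)\ne0$.  Indeed, $A^{n}p_{*}\sim p_{1}$ in the
frame $\fa$, and the path $w_{0}^{-1}$ begins at a port with frame
$\fc$.  By (P1) and Lemma \ref{transverse}, $p\sim$ a basis vector of
$\fc$, so that $|\eps(p)|\asymp\|p\|$.  Since $j$ is large,
\eqref{gate} gives $p^{t}J^{-1}p\ne0$.

It follows that the elements
\[
U_{1}^{k}U_{2}U_{1}^{-k}=\theta^{-1}\Bigl(1+(\theta^{3}-1)\,p'
\bigl(\xi'+(\theta^{-3k}-1)\,\xi'(p)\,\xi\bigr)\Bigr),\qquad k\geq1,
\]
are distinct.  They converge as $k\to\infty$, which proves (2).

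An algorithm for discreteness would now decide on which inputs $\M$
halts, contrary to the choice of $\M$.
\end{proof}

\begin{corollary}\label{groups}
Let $F\subset K$ be a number field, and let $H$ be a linear algebraic
group over $F$ that admits an $F$-homomorphism $SL_{3}\to H$ with finite
kernel.  Then no algorithm decides whether a finite subset of $H(F)$
generates a discrete subgroup of $H(K)$.  This applies with $F=\Q$ to
$SL_{n}$ and $Sp_{2n}$ for $n\geq3$, to $SO(m,n)$ for $m,n\geq3$, and
to all the split exceptional groups.
\end{corollary}

\begin{proof}
The homomorphism is a finite morphism, so it is proper on $K$-points.
Thus $\Gamma_{\nu}$ is discrete if and only if its image is.  Each of
the listed groups contains a split subgroup of type $A_{2}$.
\end{proof}

\end{document}
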